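\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ntx}{\nabla_{\!t,x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The energy-supercritical NLW without symmetry]{The focusing and defocusing energy-supercritical nonlinear wave equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $u_{tt}-\Delta u\pm|u|^pu=0$ in dimensions $d\geq3$ with $p>\frac4{d-2}$, and prove that a solution which stays bounded in the critical Sobolev space is global and scatters. No symmetry is assumed and both signs are allowed. The result covers every even $p$ in every dimension, and every $p$ when $d\leq8$ (defocusing) or $d\leq6$ (focusing). In higher dimensions, the other powers are subject to a smoothness condition.
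\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of
\begin{equation}\label{nlw}
u_{tt}-\Delta u+\mu F(u)=0,\qquad F(u)=|u|^pu,
\end{equation}
in $d\geq3$ space dimensions. The equation is \emph{defocusing} if $\mu=1$ and \emph{focusing} if $\mu=-1$. Its scaling symmetry $u\mapsto\lambda^{2/p}u(\lambda t,\lambda x)$ preserves the norm of $\vec u:=(u,u_t)$ in
$$
\HH:=\dot H^{s_c}_x\times\dot H^{s_c-1}_x,\qquad s_c:=\tfrac d2-\tfrac2p.
$$
We always assume $p>\frac4{d-2}$, that is, $s_c>1$. The energy
$$
E(u)=\int_{\R^d}e\,dx,\qquad e:=\tfrac12|\ntx u|^2+\tfrac{\mu}{p+2}|u|^{p+2},
$$
then need not be finite, and it gives no control of the critical norm when it is.

\begin{definition}[Solution]
The \emph{scattering size} of $u$ on a time interval $I$ is $\|u\|_{S(I)}:=\|u\|_{L^{(d+1)p/2}(I\times\R^d)}$. A \emph{solution} on $I$ is a distributional solution of \eqref{nlw} with $\vec u\in C(I;\HH)$ and $\|u\|_{S(J)}<\infty$ for all compact $J\subset I$. It has \emph{maximal lifespan} if it does not extend to a larger interval.
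\end{definition}

\begin{theorem}[Spacetime bounds]\label{T:main}
Let $d\geq3$, $p>\frac4{d-2}$, and $\mu=\pm1$. If $p$ is not an even integer, assume
\begin{equation}\label{range}
s_c<p+\tfrac32\quad\text{when }\mu=1,\qquad s_c<p+\tfrac32-\tfrac1p\quad\text{when }\mu=-1.
\end{equation}
Then every solution $u:I\times\R^d\to\R$ of \eqref{nlw} with $\sup_{t\in I}\|\vec u(t)\|_\HH\leq M$ obeys
$$
\|u\|_{S(I)}\leq C(d,p,M).
$$
\end{theorem}

Condition \eqref{range} holds for all $p$ when $\mu=1$ and $d\leq8$, and when $\mu=-1$ and $d\leq6$. Together with the local theory (Proposition~\ref{P:local}), the theorem yields the following.

\begin{corollary}[Blowup of the critical norm]
Let $d,p,\mu$ be as in Theorem~\ref{T:main} and let $u$ be a solution with maximal lifespan $I$. Then either $\limsup_{t\to\sup I}\|\vec u(t)\|_\HH=\infty$, or $\sup I=\infty$ and there is a solution $V$ of the linear wave equation with $\|\vec u(t)-\vec V(t)\|_\HH\to0$ as $t\to\infty$.
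\end{corollary}

The first result of this kind is due to Kenig and Merle \cite{KM}, for radial defocusing solutions in three dimensions; see also \cite{KModd} for odd dimensions. Our starting point is the paper \cite{KV} of Killip and Visan. It treats radial defocusing solutions with $s_c<\frac32$ when $3\leq d\leq6$, and with $s_c<\frac p2+1-\frac1{d+1}$ when $d\geq7$. Without symmetry, the defocusing result was proved for $d=3$ and even $p$ by Killip and Visan \cite{KV3}, and for $p=2$ and $d\geq5$ by Bulut \cite{Bu1,Bu2}. We also recall a preprint of Miao, Wu, and Zheng on the defocusing problem in $\R^4$, which we have not been able to consult.

In the focusing case, the earlier results known to us are all radial. They are due to Duyckaerts, Kenig, and Merle \cite{DKM} for $d=3$, to Dodson and Lawrie \cite{DL} for $d=5$, and to Camliyurt and Kenig \cite{CK} for odd $d\geq7$ and even $p$. The non-radial focusing case of Theorem~\ref{T:main} appears to be new for every $d$ and $p$.

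The a priori bound cannot be dropped, even when $\mu=1$. Cadiot, Ionescu, and Palasek \cite{CIP} and Shao, Wei, and Zhang \cite{SWZ} recently constructed real-valued defocusing solutions that blow up from smooth data, for certain $d$ and even $p$.

Theorem~\ref{T:main} stops short of all $p>\frac4{d-2}$: it omits the non-even powers in a bounded interval when $\mu=1$ and $d\geq9$, or $\mu=-1$ and $d\geq7$. The first condition in \eqref{range} is the one under which we construct local solutions. The extra $\frac1p$ in the second is used only in Section~\ref{SS:end}. Our constant $C(d,p,M)$ is not explicit. We also do not replace the $\limsup$ in the corollary by a limit, as is possible for radial solutions when $d=3$; see \cite{DR,DY}.

\subsection{Outline of the proof}

We follow the minimal counterexample strategy of Keraani \cite{Ker} and Kenig--Merle \cite{KM06}.

\begin{definition}[Almost periodicity]
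A solution $u$ on $I$ is \emph{almost periodic} if there are functions $x:I\to\R^d$ and $\lambda:I\to2^{\mathbb Z}$ such that the pairs
\begin{equation}\label{normalized}
\bigl(\lambda(t)^{\frac2p}u(t,x(t)+\lambda(t)\,\cdot),\ \lambda(t)^{\frac2p+1}u_t(t,x(t)+\lambda(t)\,\cdot)\bigr),\qquad t\in I,
\end{equation}
lie in a compact subset of $\HH\setminus\{0\}$.
\end{definition}

\begin{theorem}[Reduction to one scenario]\label{T:enemy}
If Theorem~\ref{T:main} fails, then there are an almost periodic solution $u$ on $\R$, a curve $b:\R\to\R^d$, and $\delta\in(0,1]$ such that for all $s,t\in\R$,
$$
\lambda(t)\leq2,\qquad|x(t)-b(t)|\lesssim1,\qquad|b(t)-b(s)|\leq(1-\delta)|t-s|.
$$
\end{theorem}

This is proved in Sections~\ref{S:compact}--\ref{S:speed}. The compactness argument is a variant of the profile decomposition \cite{BG}. It uses only weak limits, so no stability theorem is needed and the low smoothness of $F$ does little harm.

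In Section~\ref{S:decay} we show that the solution of Theorem~\ref{T:enemy} decays away from the curve $b$ almost as fast as $|x-b(t)|^{2-d}$. In particular, it has finite energy. The plan of proving subluminal speed, then decay, then finite energy is taken from \cite{KV3}. Our proofs of these steps are different and do not use the sign of $\mu$. The decay estimate rests on a splitting into incoming and outgoing waves, in the spirit of \cite{KTV}. When $\mu=1$, the Morawetz inequality then gives a contradiction (Section~\ref{S:defoc}).

When $\mu=-1$, we first show that $b$ stays at bounded distance from a straight line. We then average in time with respect to an invariant measure and apply the spectral theorem. This turns the equation for a difference of time translates of $u$ into a family of Helmholtz equations. A Carleman inequality that is uniform in the frequency produces a travelling wave, and the Pohozaev identity excludes it (Section~\ref{S:foc}).

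Such Carleman inequalities are standard in the theory of embedded eigenvalues; see \cite{KT}. The link between that theory and the absence of time-periodic waves appears in \cite{PS,ASS}. For the corresponding rigidity question at the energy-critical exponent, see \cite{DKMc} and the recent preprint \cite{Conf}.

\section{NLW background}

Constants may depend on $d$ and $p$. We write $u_N=P_Nu$ for radial Littlewood--Paley projections, with $N\in2^{\mathbb Z}$, and $\MM$ for the Hardy--Littlewood maximal operator in $x$. Set
$$
q=\tfrac{(d+1)p}2,\qquad r=\tfrac{2(d+1)}{d-1},\qquad\gamma=s_c-\tfrac12=\tfrac{d+1}r-\tfrac2p.
$$
Thus $q>r$, $\gamma>\frac12$, and $\frac1{r'}=\frac1r+\frac pq$. The norms $\|\cdot\|_q$, $\|\cdot\|_r$, $\|\cdot\|_{r'}$ are taken in spacetime.

Using \eqref{range}, we fix a non-integer $\sigma>\max\{1,\gamma\}$ such that $\sigma<p+1$ if $p$ is not even, and $\sigma>\gamma+\frac1p$ if $\mu=-1$. Then $F$ is locally of class $C^\sigma$, with polynomially growing bounds.

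\subsection{Strichartz estimates}

For $a\in C_c^\infty(\R^d\setminus\{0\})$ we have the dispersive estimate
\begin{equation}\label{disp}
\bigl\|N^{-1}a(D/N)e^{it|\nabla|}f\bigr\|_{L^r_x}\lesssim_a|t|^{-2/r}\|f\|_{L^{r'}_x}.
\end{equation}
On a given time interval, define
\begin{gather*}
\|u\|_W^2=\sum_NN^{2\gamma}\|u_N\|_r^2,\qquad\|f\|_{W'}^2=\sum_NN^{2\gamma}\|f_N\|_{r'}^2,\\
\|f\|_{Y_N}=\inf_{f=f_1+f_2}\bigl(N^{-1/2}\|f_1\|_{L^1_tL^2_x}+\|f_2\|_{r'}\bigr).
\end{gather*}

\begin{lemma}[Strichartz estimates, \cite{Str,GV}]\label{L:Str}
If $u_{tt}-\Delta u=f$, then
$$
N^{-1}\|\ntx u_N\|_r+N^{-\frac12}\|\ntx u_N\|_{L^\infty_tL^2_x}\lesssim N^{-\frac12}\|\ntx u_N(t_0)\|_{L^2_x}+\|f_N\|_{Y_N}.
$$
If in addition $\vec u(t_0)=0$, then $\|u\|_r\lesssim\|f\|_{r'}$.
\end{lemma}

Let $\mathcal G$ be the group of $g=(t_0,x_0,\lambda)\in\R\times\R^d\times2^{\mathbb Z}$, acting by
$$
u^g(t,x)=\lambda^{2/p}u(t_0+\lambda t,x_0+\lambda x).
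$$
We call $t_0$ the \emph{time} of $g$, and we give $\mathcal G$ its left-invariant measure $\sum_\lambda\lambda^{-d-1}dt_0\,dx_0$. Let $\BB_\eta(u,I)$ be the set of $g$ with time in $I$ and $|P_1u^g(0,0)|>\eta$. Put
$$
\|u\|_B=\sup_NN^{-2/p}\|u_N\|_{L^\infty_{t,x}}\lesssim\|u\|_{L^\infty_t\dot H^{s_c}_x}.
$$

\begin{lemma}[Concentration]\label{L:conc}
For $\eta>0$,
$$
\eta^q|\BB_\eta(u,I)|\lesssim\|u\|_{S(I)}^q\lesssim\eta^{q-r}\|u\|_W^r+\|u\|_B^q\,|\BB_\eta(u,I)|.
$$
In particular, $\|u\|_S^q\lesssim\|u\|_B^{q-r}\|u\|_W^r$.
\end{lemma}

\begin{proof}
The first bound follows from Chebyshev's inequality and $\sum\|u_N\|_q^q\lesssim\|u\|_q^q$. For the second, let $H=\sup_NN^\gamma|u_N|$, so that $\|H\|_r\leq\|u\|_W$. At a given point, the terms with $|u_N|\leq\eta N^{2/p}$ add up to at most
$$
\sum_N\min\{\eta N^{2/p},N^{-\gamma}H\}\lesssim\eta^{1-r/q}H^{r/q}.
$$
The others add up to $O(\|u\|_BN_*^{2/p})$, where $N_*$ is the largest frequency among them. As $2q/p=d+1$, it remains to take $q$th powers and integrate. The last claim is the case $\eta=\|u\|_B$.
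\end{proof}

Combining the two lemmas gives
\begin{equation}\label{Str}
\|\vec u\|_{L^\infty_t\HH}+\|u\|_S+\|u\|_W\lesssim\|\vec u(t_0)\|_\HH+\|u_{tt}-\Delta u\|_{W'}.
\end{equation}

\subsection{The nonlinearity}

\begin{lemma}[Chain rule]\label{L:chain}
Let $\mathfrak b_N(v)=\sum_L\min\{1,(L/N)^\sigma\}\|v_L\|_r$.

\textup{(a)} We have $\|P_NF(v)\|_{r'}\lesssim\|v\|_S^p\,\mathfrak b_N(v)$. Consequently $\|F(v)\|_{W'}\lesssim\|v\|_S^p\|v\|_W$.

\textup{(b)} If $I$ is bounded, then $\|P_NF(v)\|_{Y_N}\leq o(1)\,\mathfrak b_N(v)$ as $N\to\infty$, uniformly for $v$ in a precompact subset of $S(I)$.
\end{lemma}

\begin{proof}
Put $A=\MM v$ and $B_N=\sum_L\min\{1,(L/N)^\sigma\}\MM v_L$. We claim that
\begin{equation}\label{pointwise}
|P_NF(v)|\lesssim\MM(A^pB_N).
\end{equation}
Since $|F(v)-F(v_{\leq N})|\lesssim A^pB_N$, it suffices to show that $|P_NF(v_{\leq N})(x)|\lesssim a^pB$, where $a=A(x)$ and $B=B_N(x)$. For $L\leq N$ we have the standard bounds
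\begin{align*}
|\nabla^jv_{\leq L}(x+y)|&\lesssim L^j\langle Ly\rangle^d\,a,\\
|\nabla^jv_L(x+y)|&\lesssim L^j\langle Ly\rangle^d\MM v_L(x)\leq L^j\langle Ly\rangle^d(N/L)^\sigma B.
\end{align*}
If $B\geq a$, the first bound is enough. Otherwise choose a dyadic $L_0\sim N(B/a)^{1/\sigma}$ with $L_0\leq N$. Use the first bound for $v_{\leq L_0}$ and the second for $L_0<L\leq N$. As $\sigma$ is not an integer, it follows that $h(z)=a^{-1}v_{\leq N}(x+z/L_0)$ has $C^\sigma$ norm $O(\langle Ny\rangle^d)$ on the ball $|z|\leq L_0|y|$. As $\sigma>1$, the function $F(h)$ has $C^\sigma$ norm $O(\langle Ny\rangle^C)$ there. Hence $F(v_{\leq N}(x+y))$ differs from its Taylor polynomial at $y=0$ by $O(a^{p+1}|L_0y|^\sigma\langle Ny\rangle^C)$. The kernel of $P_N$ annihilates polynomials, so
$$
|P_NF(v_{\leq N})(x)|\lesssim a^{p+1}(L_0/N)^\sigma\sim a^pB.
$$

Part (a) follows from \eqref{pointwise}, H\"older's inequality, and Schur's test, since $0<\gamma<\sigma$. For (b), split $A^p$ according to whether $A\leq K$ or $A>K$. As $\frac12=\frac1r+\frac1{d+1}$,
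$$
\|P_NF(v)\|_{Y_N}\lesssim\bigl(N^{-1/2}|I|^{1/2}K^{p/2}\|A\|_q^{p/2}+\|A1_{A>K}\|_q^p\bigr)\mathfrak b_N(v).
$$
Choose first $K$ and then $N$ large.
\end{proof}

\subsection{Local theory}

\begin{proposition}[Local theory]\label{P:local}
There is $\eta_0>0$ with the following properties.

\textup{(a)} Each $\phi\in\HH$ is the initial data of a unique maximal-lifespan solution $u$. If the linear solution $V$ with data $\phi$ obeys $\|V\|_{S(J)}+\|V\|_{W(J)}\leq\eta_0$ on an interval $J\ni0$, then $u$ exists on $J$ and $\|u\|_{S(J)}\leq2\eta_0$. If $\|\phi\|_\HH\leq\eta_0$, then $u$ is global and the left side of \eqref{Str} is $O(\|\phi\|_\HH)$.

\textup{(b)} If $\|u\|_{S(J)}\leq\eta_0$ and $t_0\in J$, then the left side of \eqref{Str} on $J$ is $O(\|\vec u(t_0)\|_\HH)$. If the scattering size is finite near an end of the maximal lifespan, then that end is infinite and $u$ scatters there.

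\textup{(c)} Two solutions whose data agree on an open set agree on its domain of dependence.

\textup{(d)} In the sense of distributions,
\begin{align*}
\partial_te&=\nabla\cdot(u_t\nabla u),\\
\partial_t(u_t\partial_ju)&=\nabla\cdot(\partial_ju\nabla u)+\partial_j(u_t^2-e),\\
\partial_t(uu_t)&=\nabla\cdot(u\nabla u)+u_t^2-|\nabla u|^2-\mu|u|^{p+2}.
\end{align*}
\end{proposition}

\begin{proof}
Let $\Gamma$ be a truncated backward light cone. Since $q>r$, solutions belong to $L^r(\Gamma)$. If $u$ and $v$ have the same data on the base of $\Gamma$, then Lemma~\ref{L:Str} gives
$$
\|u-v\|_{L^r(\Gamma)}\lesssim\bigl(\|u\|_{L^q(\Gamma)}^p+\|v\|^p_{L^q(\Gamma)}\bigr)\|u-v\|_{L^r(\Gamma)}.
$$
Subdividing in time proves (c) and uniqueness. By \eqref{Str} and Lemma~\ref{L:chain}(a), the Picard iterates remain small in $S(J)\cap W(J)$. By the estimate just used, they converge in $L^r$ on every cone. The limit lies in $S\cap W$, and hence in $C_t\HH$ by \eqref{Str}. This proves (a). Part (b) follows from the same two estimates by a continuity argument and subdivision.

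The last identity in (d) is immediate. The first two hold for $u_{\leq N}$ up to errors bounded by $|P_{\leq N}F(u)-F(u_{\leq N})|\,|\ntx u_{\leq N}|$. The first factor is $O(N^{-\gamma})$ in $L^{r'}_{\rm loc}$ and the second is $O(N^{1/2})$ in $L^r_{\rm loc}$. As $\gamma>\frac12$, the errors vanish as $N\to\infty$.
\end{proof}

\section{Compactness}\label{S:compact}

\subsection{Weak limits}

Linear solutions with data in $\HH$ form a Hilbert space on which $\mathcal G$ acts unitarily. If $g_n\to\infty$, meaning that $g_n$ leaves every compact set, then $V^{g_n}\wto0$, uniformly for $V$ in a compact set. For a solution $u$, let $L[u,t]$ be the linear solution with the same data at time $t$. If $u$ scatters, $L[u,\pm\infty]$ denotes the limit.

\begin{lemma}[Weak limits]\label{L:weak}
Let $u_n$ be solutions on compact intervals $J_n\ni0$, bounded by $M$ in $L^\infty_t\HH$ and bounded in $S(J_n)$. Suppose that $J_n$ converges to a closed interval $J\subset[-\infty,\infty]$ and that $\vec u_n(0)\wto\phi$. Then the solution $U$ with data $\phi$ exists on $J\cap\R$ and has finite scattering size there. Moreover:

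\textup{(a)} If $J_n\ni t_n\to t$, then $L[u_n,t_n]\wto L[U,t]$.

\textup{(b)} If $s_n\in J_n$, the time of $g_n$ lies in $J_n$, and $L[u_n,s_n]^{g_n}\wto V$, then $\limsup|P_1u_n^{g_n}(0,0)|\lesssim_M\|V\|$.

\textup{(c)} Suppose that $P_1u_n^{g_n}(0,0)\to0$ for all $g_n\to\infty$ with times in $J_n$. Then $\|u_n-U\|_{S(J_n)}\to0$, and in (a) we have $L[u_n,t_n]-L[u_n,0]\to L[U,t]-L[U,0]$ in norm.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:local}(b), $u_n$ is bounded in $W$, and so $F(u_n)$ is bounded in $W'$. By Rellich and Arzel\`a--Ascoli, subsequences converge in $C_tL^{p+1}_{\rm loc}$ on the interior of $J$. Each limit solves \eqref{nlw}, lies in $S\cap W$, and has data $\phi$. So it equals $U$, and Proposition~\ref{P:local}(b) gives the first assertion.

Test $L[u_n,t_n]-L[u_n,0]$ against a linear solution with Schwartz data whose Fourier support lies in an annulus. The result is $\int_0^{t_n}\!\int F(u_n)\Psi$, where $\Psi\in L^r(\R^{1+d})$ is a linear solution of the same kind. Each $P_NF(u_n)$ converges weakly in $L^{r'}$, so (a) follows.

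Part (b) is trivial unless $\|V\|$ is small. In that case apply (a) to a subsequence of $u_n^{g_n}$. The limit $U'$ satisfies $L[U',s]=V$ for some $s\in[-\infty,\infty]$, so $\|\vec U'(0)\|_\HH\lesssim\|V\|$ by the small data theory.

We turn to (c). The set $\{L[U,t]:t\in J\}$ is compact, so $P_1(u_n-U)^{g_n}(0,0)\to0$ when $g_n\to\infty$. The same holds for bounded $g_n$, by (a). Thus $\|u_n-U\|_B\to0$ on $J_n$, and Lemma~\ref{L:conc} gives convergence in $S$. By Lemma~\ref{L:Str}, it remains to show that
$$
\sum_NN^{2\gamma}\|P_N[F(u_n)-F(U)]\|_{Y_N}^2\to0\quad\text{on }J_n.
$$
Large times contribute little, uniformly in large $n$, by Lemma~\ref{L:chain}(a). On a bounded time interval, large $N$ contribute little by Lemma~\ref{L:chain}(b). So do small $N$, since Bernstein's inequality gives $\|f_N\|_{Y_N}\lesssim N^{\frac d{d+1}-\frac12}\|f_N\|_{r'}$. For fixed $N$, the function $P_N[F(u_n)-F(U)]$ is bounded in $L^{r'}$ and tends to zero in $L^{q/(p+1)}$. It therefore tends to zero in $L^k_{t,x}$ for $k$ slightly larger than $r'$, and hence in $L^1_tL^2_x$.
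\end{proof}

\begin{corollary}[Continuity of the flow]\label{C:cont}
If $\vec u_n(0)\to\vec u(0)$ in $\HH$ and $J$ is a compact subinterval of the lifespan of $u$, then $u_n$ exists on $J$ for large $n$. Moreover, $\vec u_n\to\vec u$ in $C(J;\HH)$ and $u_n\to u$ in $S(J)$.
\end{corollary}

\begin{proof}
On a short interval, Proposition~\ref{P:local} supplies the bounds needed for Lemma~\ref{L:weak}. Part (b) of that lemma, with $s_n=0$, verifies the hypothesis of (c). The length of the interval can be taken uniform over the compact set $\vec u(J)$, so we may iterate.
\end{proof}

\subsection{Minimal counterexamples}

Suppose that Theorem~\ref{T:main} fails. Let $M_c$ be the supremum of those $M$ for which it holds; then $0<M_c<\infty$. Call a maximal-lifespan solution \emph{minimal} if $\sup_t\|\vec u(t)\|_\HH\leq M_c$ and its scattering size is infinite near both ends of its lifespan. Let $\KK$ be the set of data of minimal solutions.

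\begin{proposition}[Palais--Smale condition]\label{P:PS}
Let $u_n$ be solutions on $I_n\ni0$ with $\limsup_n\|\vec u_n\|_{L^\infty_t\HH}\leq M_c$. Suppose that their scattering sizes on $I_n\cap[0,\infty)$ and on $I_n\cap(-\infty,0]$ both tend to infinity. Then, after spatial translations and dyadic dilations, a subsequence of $\vec u_n(0)$ converges in $\HH$ to an element of $\KK$.
\end{proposition}

\begin{proof}
We pass to subsequences freely.

\emph{Step 1: a profile of infinite scattering size.} Define $J_n^k=[0,T_n^k]$ by $\|u_n\|_{S(J_n^k)}^q=k\eta_0^q$. On an interval where $\|u_n\|_S=\eta_0$ we have $\|u_n\|_W\lesssim M_c$. So by Lemma~\ref{L:conc} there is $\eta=\eta(M_c)>0$ such that $|\BB_\eta(u_n,J_n^k)|\gtrsim_{M_c}k$.

Call a sequence $g_n$ a \emph{bubble} if $g_n\in\BB_\eta(u_n,J_n^k)$ for some fixed $k$. By Lemma~\ref{L:weak}(b), every weak limit of $L[u_n,0]^{g_n}$ then has norm $\gtrsim_{M_c}1$. Hence, if $g_n^1,\dots,g_n^m$ are bubbles with $(g_n^i)^{-1}g_n^j\to\infty$ for $i\neq j$, Bessel's inequality bounds $m$ in terms of $M_c$. Choose a subsequence and such a family with $m$ as large as possible. By maximality, for each $k$ there is a compact $Z_k\subset\mathcal G$ such that
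$$
\BB_\eta(u_n,J_n^k)\subset g_n^1Z_k\cup\dots\cup g_n^mZ_k\quad\text{for large }n.
$$
By a diagonal argument there is one index $j$ such that, for infinitely many $k$, we have $|\BB_\eta(u_n,J_n^k)\cap g_n^jZ_k|\gtrsim_{M_c}k$ for all large $n$.

After translating and dilating, $g_n^j=(t_n,0,1)$. Let $v_n=u_n(t_n+\cdot)$. We may assume that $t_n\to t_\infty\in[0,\infty]$, that $T_n^k-t_n\to\tau_k\in[0,\infty]$ for each large $k$, and that $\vec v_n(0)\wto\vec U(0)$. By Lemma~\ref{L:weak}, the solution $U$ exists on $J^k=[-t_\infty,\tau_k]\cap\R$. There it has finite scattering size and norm at most $M_c$.

Dominated convergence on $Z_k$ gives $|\BB_{\eta/2}(U,J^k)|\gtrsim k$ for infinitely many $k$. Thus $\|U\|_{S(J^k)}\to\infty$, by Lemma~\ref{L:conc}. It follows that the $\tau_k$ increase to the forward end $\tau_*$ of the lifespan of $U$, and that $U$ has infinite scattering size near $\tau_*$. Also, Lemma~\ref{L:weak} applies to $v_n$ on $[-t_n,\tau]$ for every $0<\tau<\tau_*$.

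\emph{Step 2: there is nothing else.} Let $\eps>0$. By the definition of $M_c$, there are times $\tau'$ arbitrarily close to $\tau_*$ with $\|\vec U(\tau')\|_\HH^2\geq M_c^2-\eps^2$. Weak convergence then gives
\begin{equation}\label{near}
\limsup_n\|L[v_n,\tau']-L[U,\tau']\|\leq\eps.
\end{equation}
Let $g_n\to\infty$ have times in $[-t_n,\tau]$, and take $\tau'>\tau$. By \eqref{near}, the weak limits of $L[v_n,\tau']^{g_n}$ have norm at most $\eps$. As $\eps$ is arbitrary, Lemma~\ref{L:weak}(b) shows that the hypothesis of Lemma~\ref{L:weak}(c) holds on $[-t_n,\tau]$, for every $\tau<\tau_*$. So \eqref{near} implies
$$
\limsup_n\|L[v_n,-t_n]-L[U,-t_\infty]\|\leq\eps.
$$
Therefore $L[v_n,-t_n]$ converges in norm.

If $t_\infty=\infty$, then $L[u_n,0]\to0$ in $S\cap W$ on $(-\infty,0]$. By Proposition~\ref{P:local}(a), this contradicts our hypothesis at negative times. Hence $t_\infty<\infty$ and $\vec u_n(0)\to\phi:=\vec U(-t_\infty)$. The solution with data $\phi$ has the two properties of a minimal solution at positive times.

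The same argument backward in time gives a nonzero strong limit after further translations and dilations. These must stay bounded, since $\vec u_n(0)$ already converges. So the new limit is a translated dilate of $\phi$, and $\phi\in\KK$.
\end{proof}

By the definition of $M_c$, sequences as in Proposition~\ref{P:PS} exist. Thus $\KK$ is nonempty and is compact modulo translations and dilations. Hence, for small $c>0$, every element of $\KK$ is a translated dilate of an element of
$$
\KK_0=\{(\phi_0,\phi_1)\in\KK:|P_1\phi_0(0)|+|P_1\phi_1(0)|\geq c\}.
$$
This set is compact, because no sequence in it tends weakly to zero. So minimal solutions are almost periodic. For them, we always choose $x(t)$ and $\lambda(t)$ so that \eqref{normalized} lies in $\KK_0$.

Suppose that $u_n$ are minimal and $\vec u_n(0)\to\vec u(0)\neq0$. Then $u$ is minimal. By Corollary~\ref{C:cont}, for each $t$ in its lifespan the parameters $(x_n(t),\lambda_n(t))$ are precompact, and any limit point may serve as $(x(t),\lambda(t))$. Thus closed conditions on the parameters pass to the limit.

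\begin{lemma}\label{L:ap}
Let $u$ be almost periodic, with maximal lifespan $I$.

\textup{(a)} For each $\eta>0$, $\vec u(t)$ agrees outside the ball $B(x(t),C(\eta)\lambda(t))$ with data of norm at most $\eta$.

\textup{(b)} $|x(t)-x(s)|\leq|t-s|+C_0(\lambda(t)+\lambda(s))$ for some constant $C_0$.

\textup{(c)} If $\sup I<\infty$, then $\lambda(t)\lesssim\sup I-t$.

\textup{(d)} If $I=\R$, then $L[u,t]\wto0$ as $t\to\pm\infty$.
\end{lemma}

\begin{proof}
Part (a) follows from compactness and the density of $C_c^\infty\times C_c^\infty$ in $\HH$. Compactness also gives a lower bound for the norm of $\vec u(t)$ in $L^{dp/2}\times L^{dp/(p+2)}$ on a ball $B(x(t),C\lambda(t))$. By (a) and Proposition~\ref{P:local}, this norm is $O(\eta)$ outside $B(x(s),C(\eta)\lambda(s)+|t-s|)$. So the two balls meet when $\eta$ is small, which is (b). Part (c) holds because the local existence time is uniform on compact sets. Part (d) holds because $(t,x(t),\lambda(t))\to\infty$ in $\mathcal G$.
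\end{proof}

\section{The finite-time blowup solution}

The following argument is known; compare \cite[\S5]{KV} and \cite{DKMg}. The focusing case uses Levine's concavity method \cite{Lev}.

\begin{theorem}[No finite-time blowup]\label{T:global}
Every minimal solution is global.
\end{theorem}

\begin{proof}
By time reversal, it suffices to exclude $T=\sup I<\infty$. In that case Lemma~\ref{L:ap} shows that $\lambda(t)\to0$ and that $x(t)$ has a limit as $t\to T$, which we take to be $0$. For each $\eps>0$, $\vec u(s)$ then agrees outside $B(0,\eps)$ with data whose norm tends to zero as $s\to T$. By Proposition~\ref{P:local}(a) and (c), $\vec u(t)$ is supported in $|x|\leq T-t$. H\"older's and Sobolev's inequalities give
$$
|E(u(t))|\lesssim(T-t)^{d-2-\frac4p},\qquad y(t):=\|u(t)\|_{L^2}^2\lesssim(T-t)^{d-\frac4p}.
$$
The energy is conserved, so $E=0$. This is absurd if $\mu=1$.

If $\mu=-1$, then $y>0$, since $u(t)=0$ and $E=0$ would force $\vec u(t)=0$. Proposition~\ref{P:local}(d) gives
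\begin{equation}\label{levine}
\frac d{dt}\int uu_t\,dx=\tfrac{p+4}2\|u_t\|_{L^2}^2+\tfrac p2\|\nabla u\|_{L^2}^2.
\end{equation}
Hence $yy''\geq(1+\frac p4)(y')^2$, that is, $y^{-p/4}$ is concave. But a concave function cannot tend to $+\infty$ at the finite time $T$.
\end{proof}

\section{The speed of the global solutions}\label{S:speed}

In this section we complete the proof of Theorem~\ref{T:enemy}. We write $x=(x_1,x')$.

\begin{lemma}[Choice of scale]\label{L:scale}
If $u$ is minimal, there are times $t_n$ such that $\lambda(t)\leq2\lambda(t_n)$ for $|t-t_n|\leq n\lambda(t_n)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:global}, Corollary~\ref{C:cont}, and the compactness of $\KK_0$, we have $\lambda(t)\sim_n\lambda(s)$ whenever $|t-s|\leq n\lambda(s)$. If no suitable $t_n$ existed, we could find $s_0,s_1,\dots$ with $|s_{k+1}-s_k|\leq n\lambda(s_k)$ and $\lambda(s_{k+1})>2\lambda(s_k)$. Then $|s_k-s_0|\leq n\lambda(s_k)$, and so $\lambda(s_0)\sim_n\lambda(s_k)\geq2^k\lambda(s_0)$ for all $k$. This is impossible.
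\end{proof}

Rescaling about $(t_n,x(t_n))$ by $\lambda(t_n)$ and passing to a limit, we obtain a minimal solution with $\lambda\leq2$.

\begin{lemma}[No motion at the speed of light]\label{L:light}
No minimal solution satisfies $|x_1(t)-t|\leq C\lambda(t)$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Suppose that one does. Apply Lemma~\ref{L:scale}, rescale about the points $(t_n,(t_n,x'(t_n)))$, and pass to a limit. In this way we may also assume that $\lambda\leq2$.

We begin with an observation. Let $t_n\to-\infty$, and suppose that $\vec u(t_n)$ agrees on $\{x_1>t_n+c\}$ with data $\psi_n$. Assume that $\|\psi_n\|_\HH\leq\eta_0$ and that $\{\psi_n\}$ is precompact modulo translations. Then $u=0$ on $\{x_1>t+c\}$. Indeed, the global solution $v_n$ with $\vec v_n(t_n)=\psi_n$ agrees with $u$ on this set for $t\geq t_n$. Since $L[v_n,t_n]\wto0$, Lemma~\ref{L:weak}(a) shows that every weak limit of $v_n$ scatters to zero as $t\to-\infty$, and so vanishes.

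Choose $t_n\to-\infty$ such that $\lambda(t_n)$ converges. Suppose that the limit is positive. Along a subsequence, $\vec u(t_n,\cdot+(t_n,x'(t_n)))$ converges to some $\phi\neq0$. By the observation, if $\phi$ agrees on $\{x_1>c\}$ with data of norm at most $\eta_0/2$, then $\phi=0$ on $\{x_1>c\}$. This applies for large $c$.

Fix $\eps>0$ such that $\psi=\phi-\phi(\cdot+\eps e_1)$ has norm at most $\eta_0/2$. If $\phi=0$ on $\{x_1>c\}$, then $\phi=\psi$ on $\{x_1>c-\eps\}$, and so $\phi$ vanishes there too. Iterating gives $\phi=0$, a contradiction.

Hence $\lambda(t_n)\to0$. By Lemma~\ref{L:ap}(a), the observation applies for every $c>0$, with $\psi_n\to0$. Thus $u=0$ on $\{x_1>t\}$. The symmetry $(t,x)\mapsto(-t,-x)$ gives $u=0$ on $\{x_1<t\}$, so $u=0$. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:enemy}]
Let $u$ be minimal with $\lambda\leq2$. We claim that for some $n\in\mathbb N$ we have $|x(t+n)-x(t)|\leq n-1$ for all $t$. Given this, let $b$ be the piecewise linear function that agrees with $x$ on $n\mathbb Z$, and let $\delta=1/n$. Lemma~\ref{L:ap}(b) gives $|x(t)-b(t)|\lesssim1$, as required.

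Suppose that the claim fails. Translating and rotating $u$, we get minimal solutions $u_n$ with $\lambda_n\leq2$ for which $h_n(t):=x_{n,1}(t)-t$ obeys $h_n(n)-h_n(0)>-1$. The function
$$
H_n(t)=\sup_{s\geq t}\bigl(h_n(s)-C_0\lambda_n(s)\bigr)
$$
is nonincreasing, and $|H_n-h_n|\leq C_0\lambda_n$ by Lemma~\ref{L:ap}(b). So its variation on $[0,n]$ is $O(1)$. By the weak-type maximal inequality for the measure $dH_n$, there is $t_n\in[n/3,2n/3]$ with
$$
|H_n(t)-H_n(t_n)|\lesssim n^{-1}|t-t_n|\quad\text{for }t\in[0,n].
$$
Rescale $u_n$ by $\lambda_n(t_n)$ about the point $(t_n,(t_n+H_n(t_n),x_n'(t_n)))$. A subsequence converges to a minimal solution with $|x_1(t)-t|\leq C_0\lambda(t)$ for all $t$. This contradicts Lemma~\ref{L:light}.
\end{proof}

\section{Decay}\label{S:decay}

From now on $u$, $b$, and $\delta$ are as in Theorem~\ref{T:enemy}, and constants may depend on them. Put
$$
\rho=\rho(t,x)=|x-b(t)|,\qquad\alpha_*=d-2-\tfrac2p.
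$$
Fix an integer $k_0>\sigma+d$ and let
$$
\UU_N=N^{-1}|\partial_tu_N|+\sum_{j=0}^{k_0}N^{-j}|\nabla^ju_N|.
$$
We call a pair $(N,R)$ of dyadic numbers \emph{admissible} if $R\geq R_N:=\max\{1,N^{-1}\}$. Let $\Omega_{N,R}=\{\rho\geq R\}$ if $R>R_N$, and let $\Omega_{N,R}$ be all of spacetime if $R=R_N$.

\begin{proposition}[Decay and regularity]\label{P:decay}
Let $0<\alpha<\alpha_*$. Suppose either that $\beta=0$, or that $\inf\lambda>0$ and $0<\beta<\sigma-\gamma$. Then for all admissible pairs,
$$
N^{s_c}\|\UU_N1_{\Omega_{N,R}}\|_{L^\infty_tL^2_x}\lesssim\Lambda(N,R):=R^{-\alpha}(1+NR)^{-\beta}.
$$
\end{proposition}

\begin{proof}
Write $J_R=[t_0-R,t_0+R]$. All estimates will be uniform in $t_0$. We first prove the corresponding bound for
$$
m(N,R)=\sup_{t_0}N^\gamma\|\UU_N1_{\Omega_{N,R}}\|_{L^r(J_R\times\R^d)}.
$$

\emph{Step 1: preliminary bounds.} Let $R\geq R_0$, where $R_0\geq2$ is large. By Lemma~\ref{L:ap}(a) and Proposition~\ref{P:local}, on any time interval of length $R/10$ the function $u$ agrees in $\{\rho\geq R/2\}$ with a small global solution $v$. The norm of $v$ is $o(1)$ as $R\to\infty$. Hence
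$$
\eps(R):=\sup_{R'\geq R}\ \sup_{t_0}\|u1_{\rho\geq R'}\|_{S(J_{R'})}\to0\quad\text{as }R\to\infty.
$$
Moreover, $m(N,R)\lesssim1$ for $R\geq R_0$. When $R=1/N$, this is Bernstein's inequality. When $R>1/N$, write $u=v+(u-v)$. Lemma~\ref{L:Str} controls the contribution of $v$. The function $u-v$ is supported in $\rho\leq R/2$ and bounded in $\HH$, so the rapid decay of the kernel of $P_N$ controls its contribution.

If $\inf\lambda>0$, then Corollary~\ref{C:cont} shows that the functions $u(t_0+\cdot,b(t_0)+\cdot)$ are precompact in $S([-T,T])$ for each $T$. In this case $m$ is bounded on all admissible pairs.

Let $\mathcal P$ be the set of admissible pairs, restricted to $R\geq R_0$ if $\beta=0$. For $\vartheta>0$ put
$$
\Lambda_\vartheta=\Lambda+\vartheta,\qquad X=\sup_{\mathcal P}\,m/\Lambda_\vartheta<\infty.
$$
We will bound $X$ independently of $\vartheta$.

\emph{Step 2: the nonlinearity.} Let $R\geq R_0$. For $L\leq1/R$, Sobolev embedding in time and Bernstein's inequality give $\|\nabla^ju_L\|_{L^\infty_{t,x}}\lesssim L^{j+2/p}m(L,1/L)$. Summing,
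\begin{equation}\label{low}
\|\nabla^ju_{\leq1/R}\|_{L^\infty_{t,x}}\lesssim R^{-j-2/p}X(R^{-\alpha}+\vartheta).
\end{equation}
Let $\chi$ be a smooth function of $\rho/R$, with values in $[0,1]$, equal to $0$ for $\rho\leq R$ and to $1$ for $\rho\geq2R$. Put
$$
v_R:=\chi u=\sum_{L\leq1/R}u_L+(\chi-1)u_{\leq1/R}+\sum_{L>1/R}\chi u_L.
$$
Assign the frequency $L=1/R$ to the middle term. For $j\leq k_0$, the $j$th spatial derivatives of a term of frequency $L$ are $O(L^{j-\gamma}X\Lambda_\vartheta(L,R))$ in $L^r(J_R\times\R^d)$. The terms of the first sum are localized in frequency. As $\gamma>0$ and $k_0>\gamma+\beta$, it follows that $N^\gamma\|P_Nv_R\|_r\lesssim X\Lambda_\vartheta(N,R)$ for all $N$. Since $\gamma+\beta<\sigma$, Lemma~\ref{L:chain}(a) gives
\begin{equation}\label{far}
N^\gamma\|P_NF(v_R)\|_{L^{r'}(J_R\times\R^d)}\lesssim\eps(R)^pX\Lambda_\vartheta(N,R).
\end{equation}

Next, by \eqref{low} and the definition of $X$, the $L^r$ norm of $u$ on the set $\{t\in J_R,\ R\leq\rho\leq2R\}$ is $O(R^\gamma X(R^{-\alpha}+\vartheta))$. By H\"older's inequality, the integral of $|u|^{p+1}$ over this set is
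$$
O\bigl(\eps(R)^pR^{1+\alpha_*}X(R^{-\alpha}+\vartheta)\bigr).
$$
Let $R_1\geq R_0$ be a dyadic number to be chosen, and let $T\geq R_1$. Cover $J_T$ by $T/R$ intervals of length $2R$ and sum over $R_1\leq R\leq T$, using $\alpha<\alpha_*$. In the region $\rho\leq R_1$, use the bound on $u$ in $L^\infty_tL^{dp/2}_x$. We obtain
\begin{equation}\label{nearL1}
T^{-1-\alpha_*}\int_{J_T}\int_{\rho\leq T}|u|^{p+1}\lesssim\eps(R_1)^pX(T^{-\alpha}+\vartheta)+C(R_1)T^{-\alpha}.
\end{equation}
The implicit constant does not depend on $R_1$.

\emph{Step 3: incoming and outgoing waves.} Let $w_\pm=u_t\pm i|\nabla|u$. Each derivative of $u_N$ in $\UU_N$, with its factor $N^{-j}$, is a sum of terms $N^{-1}a(D/N)w_\pm$. Here $a$ is a smooth multiple of the symbol of $P_1$. By Lemma~\ref{L:ap}(d), for any such $a$,
\begin{equation}\label{nowaste}
\begin{aligned}
a(D/N)w_\pm(t)&=\mu\int_t^\infty a(D/N)e^{\pm i(t-s)|\nabla|}F(u(s))\,ds\\
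&=-\mu\int_{-\infty}^ta(D/N)e^{\pm i(t-s)|\nabla|}F(u(s))\,ds,
\end{aligned}
\end{equation}
where the improper integrals converge pointwise.

Put $z=x-b(t)$ and $\omega=\mp\xi/|\xi|$. Divide spacetime into finitely many regions, in each of which $z/|z|$ is within $\delta/4$ of a fixed unit vector $\mathbf e$. In such a region, split $a$ smoothly into a part supported in $\omega\cdot\mathbf e\geq-\delta/4$ and a part supported in $\omega\cdot\mathbf e\leq\delta/4$. Use the first formula in \eqref{nowaste} for the first part, and the second formula for the second part. In both cases $(s-t)\,z\cdot\omega\geq-\frac\delta2|s-t||z|$, and so
$$
|z+(s-t)\omega|\geq(1-\tfrac\delta2)\sqrt{|z|^2+|s-t|^2}.
$$
The kernel in \eqref{nowaste} has the phase $(x-y)\cdot\xi\pm(t-s)|\xi|$. Since $b$ has speed at most $1-\delta$, the gradient of this phase in $\xi$ obeys
\begin{equation}\label{phase}
|x-y+(s-t)\omega|\geq\tfrac\delta4\Theta-\rho(s,y),\qquad\Theta:=\rho(t,x)+|s-t|.
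\end{equation}

Fix $(N,R)\in\mathcal P$ and a dyadic $c\leq\delta/100$. We estimate \eqref{nowaste} for $(t,x)\in\Omega_{N,R}$ with $t\in J_R$. Divide the $s$-axis into $I_{2R}=J_{2R}$ and $I_T=J_T\setminus J_{T/2}$ for dyadic $T>2R$. When $cT\geq R_1$, write
$$
F(u)=F(v_{cT})+[F(u)-F(v_{cT})]\quad\text{on }I_T.
$$

Consider $F(v_{cT})$. For $T=2R$, use \eqref{disp} and the Hardy--Littlewood--Sobolev inequality. For $T>2R$, we have $|s-t|\geq T/4$, and we use \eqref{disp} and H\"older's inequality. By \eqref{far}, the contribution to $m(N,R)$ is at most a constant times
\begin{equation}\label{c1}
(R/T)^{1/r}\,\eps(R_1)^pX\Lambda_\vartheta(N,T).
\end{equation}

The remaining term is bounded by $|u|^{p+1}$ and supported in $\rho(s,y)\leq2cT$. We have $\Theta+N^{-1}\geq T/4$. Indeed, this is clear if $T>2R$ or $R>R_N$, and otherwise $R=1/N$ because $R>1$. So the left side of \eqref{phase} is at least $\frac\delta8\Theta-N^{-1}$. Integration by parts bounds the kernel of $N^{-1}a(D/N)e^{\pm i(t-s)|\nabla|}$ by
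$$
C_AN^{d-1}\bigl(N(T+\rho(t,x))\bigr)^{-A}\quad\text{for every }A.
$$
Note that $\gamma+d-1=\frac{d+1}r+1+\alpha_*$. By \eqref{nearL1}, the contribution to $m(N,R)$ is therefore at most a constant times
\begin{equation}\label{c2}
(NT)^{-1-\beta}\bigl[\eps(R_1)^pX(T^{-\alpha}+\vartheta)+C(R_1)T^{-\alpha}\bigr].
\end{equation}
Sum \eqref{c1} and \eqref{c2} over $T$, and fix $R_1$ so large that the total is at most $\frac14X\Lambda_\vartheta(N,R)+C\Lambda(N,R)$.

If $2cR\geq R_1$, this accounts for all $T$. Suppose that $2cR<R_1$. If $\beta=0$, or if $N$ stays bounded, then $m(N,R)\lesssim\Lambda(N,R)$ by Step~1. If $\beta>0$ and $N$ is large, the missing intervals lie in $J_{R_1/c}$. There $L^\gamma\|u_L\|_r\lesssim m(L,R_L)\lesssim X\Lambda_\vartheta(L,1)$ for all $L$. By Lemma~\ref{L:Str}, Lemma~\ref{L:chain}(b), and the precompactness in Step~1, these intervals contribute $o(1)X\Lambda_\vartheta(N,R)$ as $N\to\infty$.

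In all cases $m\leq\frac12X\Lambda_\vartheta+C\Lambda$ on $\mathcal P$. Hence $X\leq2C$. Letting $\vartheta\to0$ gives $m\lesssim\Lambda$ on $\mathcal P$.

\emph{Step 4: the $L^2$ bound.} Repeat Step~3 with $\vartheta=0$, now estimating $N^{s_c}\UU_N(t_0)$ in $L^2_x$. Lemma~\ref{L:Str} takes the place of \eqref{disp}. The only change is that the factor $(R/T)^{1/r}$ disappears from \eqref{c1}. The sum over $T$ still converges, because $\alpha>0$. Where Step~1 was invoked for small $R$, we use the bound on $\vec u$ in $\HH$.
\end{proof}

\begin{corollary}[Finite energy]\label{C:energy}
For every $0<\kappa<\frac{d-2}2$, uniformly in $t\in\R$ and $R\geq0$,
\begin{equation}\label{tail}
\|\ntx u(t)\|_{L^2(\rho\geq R)}\lesssim\langle R\rangle^{-\kappa}.
\end{equation}
The energy $E$ and the momentum $P=-\int u_t\nabla u\,dx$ are finite and conserved. If $\lambda(t_n)\to0$, then $\|\ntx u(t_n)\|_{L^2}\to0$ and $E=0$.
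\end{corollary}

\begin{proof}
Take $\beta=0$ and $\alpha=\kappa+s_c-1<\alpha_*$. Proposition~\ref{P:decay} gives $\|\ntx u_N\|_{L^2_x}\lesssim\min\{N^\kappa,N^{1-s_c}\}$, which is summable. For $R\geq2$ and $N>1/R$, it also gives $\|\ntx u_N\|_{L^2(\rho\geq R)}\lesssim N^{1-s_c}R^{-\alpha}$. Summing proves \eqref{tail}. By H\"older's inequality and Sobolev's inequality outside a ball,
\begin{equation}\label{pot}
\int_{\rho\geq R}|u|^{p+2}\,dx\lesssim\|u\|_{L^{2d/(d-2)}(\rho\geq R)}^2\lesssim\|\nabla u\|_{L^2(\rho\geq R)}^2.
\end{equation}
Conservation now follows from Proposition~\ref{P:local}(d). If $\lambda(t_n)\to0$, then $\|\ntx u_N(t_n)\|_{L^2}\to0$ for each $N$, by almost periodicity. Dominated convergence gives the last claim.
\end{proof}

\section{The global solutions: defocusing case}\label{S:defoc}

\begin{theorem}\label{T:defoc}
If $\mu=1$, there is no solution as in Theorem~\ref{T:enemy}.
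\end{theorem}

\begin{proof}
Here $E>0$, so $\inf\lambda>0$ by Corollary~\ref{C:energy}. Compactness and Corollary~\ref{C:cont} then give a constant $C$ such that
\begin{equation}\label{lower}
\int_t^{t+1}\!\!\int_{\rho\leq C}|u|^{p+2}\,dx\,ds\gtrsim1\quad\text{for all }t.
\end{equation}
Let $a(x)=\langle x\rangle$. This function is convex, with $\Delta a\gtrsim\langle x\rangle^{-1}$ and $\Delta^2a\leq0$. Proposition~\ref{P:local}(d) yields the Morawetz inequality \cite{Mor}
$$
-\frac d{dt}\int u_t\bigl(\nabla a\cdot\nabla u+\tfrac12u\Delta a\bigr)dx\gtrsim\int\frac{|u|^{p+2}}{\langle x\rangle}\,dx.
$$
The integral on the left is $O(E)$ by Hardy's inequality, so the right side is integrable in time. Since $|b(t)|\lesssim\langle t\rangle$, this contradicts \eqref{lower}.
\end{proof}

\section{The global solutions: focusing case}\label{S:foc}

In this section $\mu=-1$. We may assume that $b(0)=0$.

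\subsection{Motion along a straight line}

\begin{proposition}\label{P:line}
We have $\inf\lambda>0$ and $b(t)=vt+O(1)$ for some $v\in\R^d$ with $|v|<1$.
\end{proposition}

\begin{proof}
It suffices to find $v$, since $|v|\leq1-\delta$ is then automatic.

\emph{Case 1: \eqref{tail} holds for some $\kappa>\frac12$.} This is always so when $d\geq4$. Suppose that $E=0$. By H\"older's inequality and \eqref{pot},
$$
\int|uu_t|\,dx\lesssim\sum_{R\geq1}R\,\min\{R^{-\kappa},\|\ntx u(t)\|_{L^2}\}^2.
$$
So $\int uu_t\,dx$ is bounded, and \eqref{levine} holds. Hence $\|\ntx u(t)\|_{L^2}\to0$ along sequences of times tending to $+\infty$ and to $-\infty$. The increasing function $\int uu_t\,dx$ tends to zero along both, so it vanishes identically. Then \eqref{levine} gives $u=0$, which is absurd.

Thus $E\neq0$, and $\inf\lambda>0$ by Corollary~\ref{C:energy}. By \eqref{tail} and \eqref{pot}, $\int xe\,dx=Eb(t)+O(1)$. The time derivative of the left side is $P$, so we may take $v=P/E$.

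\emph{Case 2: $d=3$.} Write $f=F(u)$. We have $\int_{\rho\geq R}|u|^6\lesssim\langle R\rangle^{-3+\eps}$ for every $\eps>0$. If $4<p\leq5$, apply H\"older's inequality on dyadic shells. If $p>5$, interpolate with the bound in $L^{3p/2}$. The resulting decay rates for $f$ in $L^1$ are any numbers less than $p-2$ and $\frac{p-2}{p-4}$, respectively. In either case, for some $\eps>0$,
\begin{equation}\label{fL1}
\|f(t)\|_{L^1(\rho\geq R)}\lesssim\langle R\rangle^{-1-\eps}.
\end{equation}

For $\varrho\in\R$ and $\omega\in S^2$, put $z(t,\varrho,\omega)=(\hat u_t-i\varrho\hat u)(t,\varrho\omega)$, where $\hat u(\xi)=\int e^{-ix\cdot\xi}u\,dx$. Then
\begin{equation}\label{zeq}
\partial_tz=-i\varrho z+\hat f(t,\varrho\omega),\qquad\|\varrho z(t)\|_{L^2(\R\times S^2)}\sim\|\ntx u(t)\|_{L^2}.
\end{equation}
Let $G(t,s,\omega)$ be the function whose Fourier transform in $s$ is $i\varrho e^{it\varrho}z$. Let $k(t,s,\omega)$ be the integral of $f(t)$ over the plane $x\cdot\omega=s+t$. Then $\partial_tG=\partial_sk$. By Lemma~\ref{L:ap}(d) and Corollary~\ref{C:energy}, $G(t)\wto0$ in $L^2$ as $t\to\pm\infty$.

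Put $s_t=b(t)\cdot\omega-t$. If $t'\geq t$ and $s\geq s_t-A$, the plane $x\cdot\omega=s+t'$ lies at distance at least $\delta(t'-t)-A$ from $b(t')$. The same is true with $|t'-t|$ in place of $t'-t$ if $t'\leq t$ and $s\leq s_t+A$. So by \eqref{fL1}, for $A\geq0$,
\begin{equation}\label{kL1}
\int_t^\infty\!\!\int_{s_t-A}^\infty|k|\,ds\,dt'+\int_{-\infty}^t\int_{-\infty}^{s_t+A}|k|\,ds\,dt'\lesssim1+A.
\end{equation}
Therefore
$$
G(t)=\partial_s\int_{-\infty}^tk\,dt'=-\partial_s\int_t^\infty k\,dt'.
$$
In particular, $\mathfrak c(\omega):=\int_\R k\,dt'$ does not depend on $s$, and it is bounded by \eqref{kL1}.

Define $H=\int_{-\infty}^tk\,dt'$ for $s<s_t$, and $H=-\int_t^\infty k\,dt'$ for $s>s_t$. Then $\|H\|_{L^1_s}\lesssim1$, and $G(t)$ is the sum of $\partial_sH$ and a point mass of size $\mathfrak c(\omega)$ at $s_t$. Taking Fourier transforms,
\begin{equation}\label{zasym}
z(t,\varrho,\omega)=\frac{\mathfrak c(\omega)}{i\varrho}\,e^{-i\varrho\,b(t)\cdot\omega}+O(1),
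\end{equation}
uniformly in all the variables.

Suppose first that $\mathfrak c=0$ almost everywhere. Then $\|\ntx u_N\|_{L^2_x}\lesssim N^{3/2}$. Use this for $N\leq R^{-1/2}$ and Proposition~\ref{P:decay} for larger $N$. We find
$$
\|\ntx u(t)\|_{L^2(\rho\geq R)}\lesssim R^{-3/4}+R^{\frac{s_c-1}2-\alpha}
$$
for all $\alpha<\alpha_*=s_c-\frac12$. As $s_c>1$, we are in Case~1.

Suppose now that $\mathfrak c\neq0$. By \eqref{zeq} and \eqref{zasym}, $\|\ntx u(t)\|_{L^2}\gtrsim1$. So $\inf\lambda>0$, by Corollary~\ref{C:energy}. Integrate the equation in \eqref{zeq} from $0$ to $t$, insert \eqref{zasym}, and let $\varrho\to0$. This gives
$$
\mathfrak c(\omega)\bigl(t-b(t)\cdot\omega\bigr)-Q(t)=O(1),\qquad Q(t):=\int_0^t\!\!\int f\,dx\,dt'.
$$
Hence $(t,b(t),Q(t))$ stays at bounded distance from the kernel of the linear map
$$
\R^5\ni(\tau,y,Q)\mapsto\mathfrak c(\omega)(\tau-y\cdot\omega)-Q\in L^2(S^2).
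$$
A nonzero affine function vanishes only on a null subset of $S^2$. So this kernel contains no nonzero vector with $Q=0$, and it has dimension at most one. As $t$ is unbounded, the kernel is spanned by a vector $(1,v,Q_0)$. Thus $b(t)=vt+O(1)$.
\end{proof}

\subsection{A Carleman inequality}

\begin{lemma}\label{L:Carleman}
Let $\tau\in\{\frac14,\frac34,\frac54,\dots\}$ and $\omega\in\R\setminus\{0\}$. Suppose that $W\in H^1(\R^d)$ solves $(\Delta+\omega^2)W=f$, where $\langle y\rangle^{\tau+1}f\in L^2$. Then
$$
\tau\bigl\||y|^{\tau-1}W\bigr\|_{L^2}+\bigl\|\nabla(|y|^\tau W)\bigr\|_{L^2}+|\omega|\bigl\||y|^\tau W\bigr\|_{L^2}\lesssim\bigl\||y|^{\tau+1}f\bigr\|_{L^2},
$$
with a constant that depends only on $d$.
\end{lemma}

\begin{proof}
By orthogonality, we may assume that $W$ is a function $h(s)$ of $s=|y|$ times a spherical harmonic of degree $l$. Put $\nu=l+\frac{d-2}2$, $s=e^\theta$, and $Z(\theta)=s^{\tau+\frac{d-2}2}h(s)$. The claim then follows from the one-dimensional inequality
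\begin{equation}\label{1d}
(\tau+\nu)\|Z\|+\|Z'\|+|\omega|\|e^\theta Z\|\lesssim\|\mathcal LZ\|.
\end{equation}
Here the norms are those of $L^2(d\theta)$, and
$$
\mathcal L=\mathcal A-2\tau\partial_\theta,\qquad\mathcal A=\partial_\theta^2+\tau^2-\nu^2+\omega^2e^{2\theta}.
$$

For compactly supported $Z$, integration by parts gives
\begin{align*}
\|\mathcal LZ\|^2&=\|\mathcal AZ\|^2+4\tau^2\|Z'\|^2+4\tau\omega^2\|e^\theta Z\|^2,\\
\langle\mathcal AZ,Z\rangle&=-\|Z'\|^2+(\tau^2-\nu^2)\|Z\|^2+\omega^2\|e^\theta Z\|^2.
\end{align*}
The first identity controls the last two terms in \eqref{1d}. The two together give
$$
|\tau^2-\nu^2|\,\|Z\|^2\lesssim\|\mathcal LZ\|\|Z\|+\tau^{-1}\|\mathcal LZ\|^2.
$$
Since $|\tau-\nu|\geq\frac14$, we have $|\tau^2-\nu^2|\gtrsim\tau+\nu$ and $\tau|\tau^2-\nu^2|\gtrsim(\tau+\nu)^2$. This proves \eqref{1d} for such $Z$.

A cutoff argument extends \eqref{1d} to all $Z\in H^1(\R)$ with $\mathcal LZ\in L^2$. So it remains to check that our $Z$ lies in $H^1$. Near $\theta=-\infty$, this follows from Hardy's inequality. For $s\geq1$, the function $k=s^{\frac{d-1}2}h$ solves
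$$
k''+\bigl(\omega^2-(\nu^2-\tfrac14)s^{-2}\bigr)k=g,\qquad s^{\tau+1}g\in L^2(ds).
$$
The quantity $\mathcal E=(|k'|^2+\omega^2|k|^2)^{1/2}$ is square integrable and obeys $|\mathcal E'|\lesssim_{\omega,\nu}s^{-2}\mathcal E+|g|$. Gronwall's inequality gives $\mathcal E(s)\lesssim_{\omega,\nu}\int_s^\infty|g|$. By Hardy's inequality, $s^\tau\mathcal E\in L^2(ds)$. As $Z=s^{\tau-\frac12}k$, this is what we need.
\end{proof}

\subsection{Reduction to a travelling wave}\label{SS:end}

\begin{theorem}\label{T:foc}
If $\mu=-1$, there is no solution as in Theorem~\ref{T:enemy}.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:line} and a rotation, we may take $b(t)=vt$ with $v=|v|e_1$, and we have $\inf\lambda>0$.

\emph{Step 1: the potential.} Since $\sigma>\gamma+\frac1p$, we can choose $\beta<\sigma-\gamma$ and $\theta\in(0,1)$ with $\beta>\frac{2-\theta}p$. Apply Proposition~\ref{P:decay} with this $\beta$ and with $\alpha=\frac2p<\alpha_*$. Sobolev embedding on balls of radius $1/N$ gives
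$$
\|u_N(t)\|_{L^{pd/\theta}(\rho\geq2R)}\lesssim N^{\frac{2-\theta}p}\Lambda(N,R).
$$
When $R=R_N$, this holds on all of $\R^d$. Summing over $N$ gives $\|u(t)\|_{L^{pd/\theta}(\rho\geq R)}\lesssim\langle R\rangle^{-\frac{4-\theta}p}$ for all $R\geq0$. Hence
\begin{equation}\label{V}
\sup_t\bigl\|\langle\rho\rangle^3|u(t)|^p\bigr\|_{L^{d/\theta}_x}\lesssim1.
\end{equation}

\emph{Step 2: averaging in time.} Let $\Sigma$ be the closure in $\HH$ of $\{\vec u(t,\cdot+vt):t\in\R\}$. It is compact and does not contain $0$. Write $u_\phi$ for the solution with data $\phi$. By Corollary~\ref{C:cont}, $\Phi_t\phi=\vec u_\phi(t,\cdot+vt)$ defines a continuous flow on $\Sigma$. By Fatou's lemma, \eqref{tail} and \eqref{V} hold uniformly on $\Sigma$.

The Krylov--Bogolyubov theorem provides an invariant Borel probability measure on $\Sigma$. Let $\mathsf U_t$ be composition with $\Phi_t$. This is a strongly continuous unitary group on $L^2(\Sigma)$.

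For $\phi=(\phi_0,\phi_1)\in\Sigma$ and $y\in\R^d$, put $\mathbf u(\phi,y)=\phi_0(\sqrt{1-|v|^2}\,y_1,y')$. Fix $h\in\R$ and define
$$
\mathbf w=\mathsf U_h\mathbf u-\mathbf u,\qquad\mathbf f=F(\mathsf U_h\mathbf u)-F(\mathbf u).
$$
By \eqref{tail}, $\mathbf w$ is bounded in $H^1_y$, uniformly in $\phi$. Also $|\mathbf f|\lesssim\mathbf V|\mathbf w|$, where $\mathbf V=|\mathsf U_h\mathbf u|^p+|\mathbf u|^p$. By \eqref{V}, $\langle y\rangle^3\mathbf V$ is bounded in $L^{d/\theta}_y$. In particular, $\mathbf f$ is bounded in $L^2_y$. With $a=|v|/\sqrt{1-|v|^2}$, equation \eqref{nlw} gives
\begin{equation}\label{moving}
(\partial_t^2-2a\,\partial_t\partial_{y_1}-\Delta_y)\,\mathsf U_t\mathbf w=\mathsf U_t\mathbf f.
\end{equation}

By the spectral theorem, there is a unitary map from $L^2(\Sigma)$ onto a space $L^2(d\zeta)$ that turns $\mathsf U_t$ into multiplication by $e^{it\omega(\zeta)}$, with $\omega$ real. Apply it for each $y$, and let $W_\zeta(y)$ and $f_\zeta(y)$ be the images of $\mathbf w$ and $\mathbf f$. For almost every $\zeta$ we have $W_\zeta\in H^1$, and \eqref{moving} becomes
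$$
\bigl(\Delta+(1+a^2)\omega^2\bigr)\bigl(e^{ia\omega y_1}W_\zeta\bigr)=-e^{ia\omega y_1}f_\zeta.
$$
Moreover, $W_\zeta=0$ when $\omega(\zeta)=0$, because $W_\zeta$ is $e^{ih\omega}-1$ times the image of $\mathbf u$.

Let $\|\cdot\|$ denote the norm in $L^2(\Sigma\times\R^d)$, and put $A_\tau=\||y|^{\tau+1}\mathbf f\|$. Suppose that $\tau\in\{\frac14,\frac34,\dots\}$ and $A_\tau<\infty$. Apply Lemma~\ref{L:Carleman} and integrate in $\zeta$. The third term in that lemma absorbs the derivative of $e^{ia\omega y_1}$, and we obtain
\begin{equation}\label{avg}
\tau\bigl\||y|^{\tau-1}\mathbf w\bigr\|+\bigl\|\nabla(|y|^\tau\mathbf w)\bigr\|\lesssim A_\tau,
\end{equation}
uniformly in $\tau$.

\emph{Step 3: unique continuation.} For any $\tau\geq0$,
$$
\langle y\rangle^{\frac12}|y|^{\tau+1}|\mathbf f|\lesssim\langle y\rangle^3\mathbf V\cdot\bigl(|y|^{\tau-1}|\mathbf w|\bigr)^{1-\theta}\bigl(|y|^\tau|\mathbf w|\bigr)^\theta.
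$$
So H\"older's inequality and the embedding $\dot H^1\subset L^{2d/(d-2)}$ give
\begin{equation}\label{holder}
\bigl\|\langle y\rangle^{\frac12}|y|^{\tau+1}\mathbf f\bigr\|\lesssim\bigl\||y|^{\tau-1}\mathbf w\bigr\|^{1-\theta}\bigl\|\nabla(|y|^\tau\mathbf w)\bigr\|^\theta.
\end{equation}
Taking $\tau=0$ and using Hardy's inequality shows that $A_{1/4}<\infty$. By \eqref{avg} and \eqref{holder},
$$
A_\tau+A_{\tau+\frac12}\lesssim\tau^{\theta-1}A_\tau
$$
whenever $\tau\in\{\frac14,\frac34,\dots\}$ and $A_\tau<\infty$. By induction, all of these $A_\tau$ are finite. Since $\theta<1$, the same inequality forces $A_\tau=0$ for large $\tau$. Then $\mathbf w=0$, by \eqref{avg}.

Letting $h$ run through the rationals, we find $\phi\in\Sigma$ such that $u_\phi(t,x+vt)$ does not depend on $t$. Then $Q=\mathbf u(\phi,\cdot)$ is a nonzero solution of $-\Delta Q=|Q|^pQ$ in $\dot H^1\cap L^{p+2}$. It is of class $C^2$, by \eqref{V} and elliptic regularity. Multiplying the equation by $Q$ and by $y\cdot\nabla Q$ gives the Pohozaev identities \cite{Poh}
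$$
\int|\nabla Q|^2=\int|Q|^{p+2},\qquad\tfrac{d-2}2\int|\nabla Q|^2=\tfrac d{p+2}\int|Q|^{p+2}.
$$
These are incompatible, because $p\neq\frac4{d-2}$.
\end{proof}

Theorems~\ref{T:enemy}, \ref{T:defoc}, and~\ref{T:foc} together prove Theorem~\ref{T:main}.

\end{document}
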